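# A Polynomial-Time Approximation Scheme for Node Multiway Cut in Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(1+\varepsilon)$-approximation for Node Multiway Cut in planar graphs, with arbitrary vertex weights and any number of terminals. The best factor previously known was $2$, and an approximation scheme was known only for deleting edges.

## 1 Introduction

Node Multiway Cut is one of the basic graph partitioning problems. We are given a graph $G=(V,E)$, a set $T\subseteq V$ of pairwise non-adjacent *terminals*, and weights $w\colon V\setminus T\to\mathbb Q_{\ge0}$. We seek a set $X\subseteq V\setminus T$ of minimum weight, denoted $\mathrm{OPT}$, such that no component of $G-X$ contains two terminals. The problem contains Edge Multiway Cut (subdivide every edge) and Vertex Cover (attach a pendant terminal to every vertex). Both reductions preserve planarity.

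Dahlhaus et al. [DJP+94] showed that even the edge version is NP-hard in planar graphs. Garg, Vazirani, and Yannakakis [GVY04] obtained the factor $2-2/|T|$ for the node version in general graphs, where no constant below $2$ is possible under the Unique Games Conjecture [KR08]. In planar graphs, both special cases above have approximation schemes, due to Baker [Bak94] and to Bateni, Hajiaghayi, Klein, and Mathieu [BHKM12]. Neither method covers the node version. The constraints are not local, and one deleted vertex can border arbitrarily many terminal regions, whereas a deleted edge borders at most two. To our knowledge, $2$ has remained the best constant for planar graphs, even with unit weights.

### 1.1 Our results

We show that planarity allows every factor above $1$.

**Theorem 1.** *For every fixed $\varepsilon>0$, there is a deterministic polynomial-time $(1+\varepsilon)$-approximation algorithm for Node Multiway Cut in planar graphs.*

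The exponent of the running time is $O(\varepsilon^{-20})$.

The main idea comes from the work of Traub and Zenklusen [TZ21] on Weighted Tree Augmentation. They improve a solution using components that may be large but are *thin* with respect to a tree. A dynamic program finds the best thin component, and a decomposition theorem splits an optimal solution into thin components at a small loss. We prove counterparts of both statements and use them in a local search.

There are two obstacles. First, our dynamic program must certify that terminals are separated without knowing which regions they occupy. We express this by linear equations, only few of which are violated by any part of a thin solution. Second, no tree is given. We derive one from the current solution together with a cheap auxiliary subgraph, which we call a *skeleton*.

### 1.2 Further related work

The closest work is [BHKM12]. Like that paper, we pass to a dual picture and use the prize-collecting clustering of Bateni, Hajiaghayi, and Marx [BHM11]. We do not build a spanner.

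Exact algorithms for few terminals [KM12, CdV17] describe dual solutions by their homotopy, and our equations are a homological variant of this idea. Dynamic programming along a known solution whose union with an optimal one has small width was used by Klein and Marx [KM14] for Subset TSP. Our partition into pieces is in the tradition of [Bak94, KPR93], and we bound widths by the tree–cotree argument used, for instance, in [Kle08]. For planar Node Multiway Cut itself, a polynomial kernel [JPvL18] and subexponential parameterized algorithms [MMNT22] are known.

We use three published results without proof. They are stated as Theorems 2, 10, and 17.

### 1.3 Organization of the paper

Section 2 reformulates the problem as one of enclosing points in the plane. Section 3 presents the algorithm, states the three results on which it rests, and derives Theorem 1. These results are proved afterwards: the decomposition theorem in Section 4, the dynamic program in Section 5, and the construction of skeletons in Section 6.

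## 2 Preliminaries

We assume $\varepsilon\le 1/2$, and $O(\cdot)$ hides only absolute constants. Plane graphs may have parallel edges and are identified with their drawings. For a subgraph $H$, let $w(H)$ be the weight of its vertices, and let $\operatorname{enc}(H)$ be the complement of its unbounded face. We say that $H$ *encloses* the points of $\operatorname{enc}(H)$. A *hole* of a face is a bounded component of its complement. A *cell* is a bounded face of a connected subgraph. We use the following standard facts.

- **(P1)** Two points lie in different faces of $H$ if and only if they lie in different faces of some component of $H$.
- **(P2)** The boundary $\partial z$ of a cell $z$ is connected. If a connected subgraph $J$ lies in $z$, then so does $\operatorname{enc}(J)$.
- **(P3)** Of two disjoint connected subgraphs, either one lies in a bounded face of the other, or they enclose disjoint sets. Of two cells with disjoint boundaries, either one contains the closure of the other, or their closures are disjoint.

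For a set $U$ of bounded faces, $\partial U$ is the subgraph formed by the edges with exactly one side in $U$. We can minimize $w(\partial U)$ plus a linear function of $U$, with some faces forced in or out, in polynomial time. Indeed, this is a minimum cut problem in the hypergraph whose nodes are the faces and whose hyperedges are the vertices.

An *enclosure instance* $I=(K,w,T,c)$ consists of a connected loopless plane graph $K$, vertex weights $w\ge0$, a set $T$ of points (*terminals*) in distinct bounded faces, and penalties $c_t>0$. Fix a point $\infty$ in the unbounded face. A subgraph $H$ *isolates* $T'\subseteq T$ if no face of $H$ contains two points of $T'\cup\{\infty\}$. A *solution* is a pair $(H,Q)$ such that $H$ isolates $T\setminus Q$. Its cost is $w(H)+c(Q)$, and we say that it *gives up* $Q$. Thus $\operatorname{opt}(I)\le c(T)$. For a region $z$, we write $c(z)$ for the total penalty of the terminals in $z$.

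The instance is *standard* if the boundary of the unbounded face has weight $0$ and, for each $t\in T$, the boundary of the face containing $t$ has weight at most $c_t$.

To reduce to standard instances, call a family $(U_t)_{t\in T}$ of vertex sets of $G$ *regular* if $t\in U_t$ and the sets are pairwise disjoint and non-adjacent. Let $n_U(v)$ be the number of $t$ with $v\in N(U_t)$, and set $x^U_v=\min\{1,n_U(v)/2\}$. Then $x^U$ is feasible for the linear program
$$\min\{w^\top x : x\ge0,\ x(P)\ge1\text{ for every path $P$ between two terminals}\},$$
which has one variable for each non-terminal.

**Theorem 2** ([GVY04]). *One can compute in polynomial time a regular family $U$ of connected sets such that $x^U$ is optimal for this linear program.*

**Lemma 3.** *Suppose that we can find, for every standard instance, a solution of cost at most $\operatorname{opt}(I)+O(\varepsilon)c(T)$ in polynomial time. Then planar Node Multiway Cut has a $(1+O(\varepsilon))$-approximation.*

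*Proof.* Take $U$ from Theorem 2 and let $\bar U=\bigcup_tU_t$. We first show that some optimal solution avoids $\bar U$, a fact due to Guillemot [Gui11]. Let $X$ be optimal and let $W_t$ be the component of $G-X$ containing $t$. Define
$$X^+=\{v\notin X: v\in N(U_t)\setminus W_t\text{ for some }t\},\qquad X'=(X\setminus\bar U)\cup X^+ .$$
A path between two terminals in $G-X'$ would contain a subpath from some $U_t$ to another $U_{t'}$ whose inner vertices avoid $\bar U$. These inner vertices avoid $X$, the first lies in $W_t$, and the last lies in $W_{t'}$. This is impossible, so $X'$ is feasible.

Now replace each $U_t$ by $U_t\cap W_t$. This increases $x^U$ only on $X\cap\bar U$, and there by at most $1/2$. It decreases $x^U$ by at least $1/2$ on $X^+$. Optimality of $x^U$ gives $w(X^+)\le w(X\cap\bar U)$, so $X'$ is optimal.

The set $X'$ contains all vertices with $n_U(v)\ge2$. We put these vertices into our solution, delete them, and contract each $U_t$ to $t$. The values $c_t:=w(N(t))$ in the resulting graph satisfy $c(T)\le2w^\top x^U\le2\,\mathrm{OPT}$. We treat separately each component of this graph that has at least two terminals.

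Embed the component and form its radial graph. This graph has a vertex for every vertex, a vertex of weight $0$ for every face, and an edge for every corner. Let $K$ be obtained by deleting the terminals, which we keep as points. Then $K$ is connected, and the face containing $t$ has boundary weight $c_t$. Each face of the radial graph contains exactly one edge of the component. Hence $X$ is a multiway cut if and only if the subgraph of $K$ induced by $X$ and the face vertices has no two terminals in one face.

Finally, surround $K$ and the terminals by a triangle of weight $0$, attached to $K$ by one edge, and give up all terminals with $c_t=0$. The result is a standard instance whose optimum is at most that of the component. A solution $(H,Q)$ yields a multiway cut of no larger weight, consisting of the original vertices in $H$ and the sets $N(t)$ for the given-up terminals $t$. ∎

## 3 Local search with thin moves

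Exchanging constantly many vertices does not lead to a good approximation. Join an undeletable vertex to one terminal by $m'$ paths of length two, and to another terminal by $m\ll m'$ such paths. With unit weights, the cut consisting of the $m'$ middle vertices cannot be improved by adding fewer than $m$ vertices. So our moves must be large, and we need a structure that keeps them searchable.

**Definition 4** (skeleton). A *$\kappa$-skeleton* of an enclosure instance is a nonempty subgraph without isolated vertices in which every face has at most $\kappa$ holes and contains at most $\kappa$ terminals.

A cheap skeleton need not exist, but one does after splitting the instance.

**Theorem 5** (skeleton theorem). *Given a standard instance $I$, one can compute in polynomial time instances $I_1,\dots,I_m$, whose terminal sets $T_j$ partition $T$ and keep their penalties, and a $\kappa$-skeleton $R_j$ of each $I_j$, where $\kappa=O(\varepsilon^{-10})$, such that:*

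1. *$\sum_jw(R_j)=O(\varepsilon^{-4})\,c(T)$;*
2. *$\sum_j\operatorname{opt}(I_j)\le\operatorname{opt}(I)+O(\varepsilon)c(T)$;*
3. *solutions of the $I_j$ of costs $\gamma_j\le c(T_j)$ can be combined in polynomial time into a solution of $I$ of cost at most $\sum_j\gamma_j+O(\varepsilon)c(T)$.*

We prove this in Section 6. For now, fix an instance with a $\kappa$-skeleton $R$. Let $N$ be the number of faces of $K$, let $T^+=T\cup\{\infty\}$, and let $c_\infty=+\infty$. We maintain a solution $(A,Q_A)$ of cost $\gamma$ that is *clean*, meaning that every component of $A$ encloses a terminal. By (P1), all other components can be deleted. Set $B=R\cup A$.

**Observation 6.** *Every face of $B$ has at most $2\kappa$ holes and contains at most $\kappa$ terminals.*

*Proof.* Let $\psi$ be a face of $B$ inside the face $\varphi$ of $R$. A hole of $\psi$ either contains a hole of $\varphi$ or lies in $\varphi$. In the second case it is the set enclosed by a component of $A$, so it contains a terminal of $\varphi$. Distinct holes are disjoint. ∎

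**The tree.** Let $H$ be a nonempty subgraph without isolated vertices. Its *items* are its edges and the points of $T^+$. An edge has two *sides* and a point has one. The *tie graph* of $H$ has the items as nodes. Its edges, called *ties*, each join two sides that face the same face of $H$. There are two kinds.

- For each corner of $H$, a *corner tie* joins the two sides forming that corner.
- In each face $f$, we choose one side facing $f$ from every component of $H$ incident to $f$. We join these sides and the points in $f$ by a path of *jumps*.

This is the medial graph of $H$, made connected by bridges. It is a plane graph of maximum degree at most $8$, with one face for each vertex of $H$ and one for each face of $H$. Its dual consists of the vertex–face incidences of $H$, together with loops.

We call the items of $B$ *tokens* and fix a spanning tree $\mathcal T$ of the tie graph of $B$. By Observation 6, each face of $B$ contains at most $4\kappa$ jumps. For each tie of $\mathcal T$ we fix a *route*, which is a walk in the dual of $K$ between the two sides of the tie that crosses no edge of $B$. For a corner tie, the route crosses exactly the edges of $K$ in that corner.

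**Moves.** A move labels parts of the plane by terminals and keeps the current solution where the label is $0$. Formally, a *label* is either $0$ or a unit vector in $\mathbb Z_2^{T^+\cup\{\circ\}}$, which we identify with its index. The symbol $\circ$ will mark regions that belong to no terminal.

A *tile* is an edge of $K$ or a point of $T^+$, with a label on each of its sides. The *value* of an edge tile is the sum of its two labels. If this value is nonzero, the tile *buys* the endpoints of its edge. A *draft* $Y$ is a multiset of tiles in which no token occurs twice. Let $x_Y(e)$ be the sum of the values of its tiles on the edge $e$. The *defect* of $Y$ has the following entries:

- for each vertex $v$ of $K$, the sum of $x_Y(e)$ over the edges $e$ at $v$;
- for each tie of $\mathcal T$, the sum of the labels on its two sides and of $x_Y(e)$ over the edges crossed by its route. Tokens absent from $Y$ contribute nothing.

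The defect is additive under unions of drafts. We view it as a binary matrix with one row for each entry. A *move* is a draft that contains every token and has defect zero.

For each $v\in V(A)$, fix a side $s_v$ of an edge of $A$ at $v$. We say that $Y$ *keeps* $v$ if it assigns label $0$ to $s_v$. It *gives up* a point $t$ if it assigns to $t$ a label outside $\{0,t\}$, or if it assigns $0$ and $t\in Q_A$. We define
$$\operatorname{cost}(Y)=w(\text{bought vertices})+w(\text{kept vertices})+c(\text{given-up points}).$$

**Definition 7** ($k$-thin move). A move $Y$ with at most one tile per edge is *$k$-thin* if it can be split recursively into two parts, down to single tiles, such that every part $Y'$ that occurs satisfies the following:

1. at most $k$ ties of $\mathcal T$ join a token of $Y'$ to a token outside $Y'$;
2. at most $k$ vertices, called the *portals* of $Y'$, are bought by both $Y'$ and $Y\setminus Y'$;
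3. the defect matrix of $Y'$ has at most $k$ ones.

A thin move may change arbitrarily many vertices. Nevertheless, we can match the best one, as we prove in Section 5.

**Lemma 8.** *One can compute, with $(|E(K)|+|T|)^{O(k)}$ arithmetic operations, a clean solution whose cost is at most that of every $k$-thin move.*

The next theorem, proved in Section 4, shows that thin moves realize almost all of the possible improvement.

**Theorem 9** (decomposition theorem). *For $\beta\in(0,1)$ there is $k=O(\kappa/\beta^2)$ with the following property. For every solution $(O,Q_O)$, of cost $\gamma^*$, there are $k$-thin moves $Y_1,\dots,Y_p$ with $p\le N$ and*
$$\sum_{i=1}^p\bigl(\gamma-\operatorname{cost}(Y_i)\bigr)\ \ge\ \gamma-\gamma^*-2\beta\,w(B\cup O).$$

> **Algorithm 1: Local search**
>
> *Input:* an enclosure instance with a $\kappa$-skeleton $R$, and $\beta\in(0,1)$.
>
> 1. Set $(A,Q_A)=(\emptyset,T)$ and take $k$ from Theorem 9.
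> 2. Build $\mathcal T$ from $R\cup A$ and compute a solution by Lemma 8.
> 3. If it is cheaper than $(A,Q_A)$ by at least $\beta c(T)/N$, make it the current solution and go to step 2. Otherwise, return $(A,Q_A)$.

*Proof of Theorem 1.* Algorithm 1 starts at cost $c(T)$, so it makes at most $N/\beta$ improvements. When it stops, every $k$-thin move $Y$ satisfies $\gamma-\operatorname{cost}(Y)<\beta c(T)/N$. Apply Theorem 9 to an optimal solution. Since $w(A)$ and $w(O)$ are at most $c(T)$, we obtain
$$\gamma\le\gamma^*+2\beta w(R)+5\beta c(T).$$
Given a standard instance $I$, we run Algorithm 1 with $\beta=\varepsilon^5$ on each instance from Theorem 5 and combine the results. By the three properties in that theorem, the cost is at most $\operatorname{opt}(I)+O(\varepsilon)c(T)$. Moreover, $k=O(\varepsilon^{-20})$. Lemma 3 and a rescaling of $\varepsilon$ finish the proof. ∎

## 4 Proving the decomposition theorem

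We may assume that $O$ has no isolated vertices. Let $H=B\cup O$. We partition the faces of $H$ into pieces of bounded diameter with cheap boundaries. Each piece gives a move that installs $O$ inside the piece and keeps $A$ outside it. We then show that these moves are thin.

### 4.1 The pieces and their moves

**Theorem 10** (sparse covers; [BLT14], see also [Fil24]). *There are absolute constants $\alpha$ and $s$ such that, for every planar graph and every $\rho\ge1$, there is a family of vertex sets of diameter at most $\alpha\rho$ such that every vertex lies in at most $s$ of the sets and every ball of radius $\rho$ is contained in one of them.*

Let $\Gamma$ be the vertex–face incidence graph of $H$, which is planar. For a set $\Pi$ of faces of $H$, let $\operatorname{int}\Pi$ consist of the vertices of $H$ all of whose incident faces are in $\Pi$. Let $\operatorname{bd}\Pi$ consist of those incident to faces both in and outside $\Pi$.

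**Lemma 11.** *The faces of $H$ can be partitioned into pieces $\Pi$ of diameter at most $\Delta=O(1/\beta)$ in $\Gamma$ such that $\sum_\Pi w(\operatorname{bd}\Pi)\le\beta w(H)$.*

*Proof.* Apply Theorem 10 to $\Gamma$ with $\rho=\lceil2s^2/\beta\rceil$, and order the resulting sets. For each set $U$, let $d_U(y)$ be the distance from $y$ to the complement of $U$. Choose $\theta\in\{1,\dots,\rho\}$ uniformly at random. Assign each face $f$ to the first $U$ with $d_U(f)>\theta$; such a set exists. A piece consists of the faces assigned to one set.

If a face at a vertex $v$ is assigned to $U$, then $v\in U$. So at most $s$ pieces meet at $v$. If two pieces meet at $v$, then for some $U\ni v$ the faces at $v$ disagree on whether $d_U>\theta$. This forces $\theta\in\{d_U(v)-1,d_U(v)\}$, which happens for some $U\ni v$ with probability at most $2s/\rho$. Hence the expected sum is at most $2s^2w(H)/\rho\le\beta w(H)$. ∎

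Fix a piece $\Pi$. Let $H_\Pi$ consist of $B$ and the edges of $O$ incident to a face in $\Pi$. Every face of $H_\Pi$ either belongs to $\Pi$ or is made up of faces outside $\Pi$.

Label each face of $O$ by the point of $T^+\setminus Q_O$ that it contains, or by $\circ$ if there is none. Each face in $\Pi$ inherits the label of the face of $O$ containing it. All other faces of $H_\Pi$ receive label $0$. Let $Y_\Pi$ contain one tile for each item of $H_\Pi$, in which every side carries the label of its face.

Each entry of the defect of $Y_\Pi$ is a sum of labels of sides. These sides come in *pairs* that face the same face of $H_\Pi$. At a vertex, the pairs are the corners. For a tie, they are the consecutive sides met along its route. Hence the defect is zero, and $Y_\Pi$ is a move.

**Lemma 12.** $\sum_\Pi(\gamma-\operatorname{cost}(Y_\Pi))\ge\gamma-\gamma^*-2\beta w(H)$.

*Proof.* A tile of nonzero value either lies on the boundary of $\Pi$ or is an edge of $O$ with both sides in $\Pi$. So every bought vertex lies in $\operatorname{bd}\Pi$ or in $V(O)\cap\operatorname{int}\Pi$. No vertex of $\operatorname{int}\Pi$ is kept. The given-up points are those of $Q_O$ inside $\Pi$ and those of $Q_A$ outside $\Pi$. Therefore
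$$\gamma-\operatorname{cost}(Y_\Pi)\ge w(V(A)\cap\operatorname{int}\Pi)+c(Q_A\cap\Pi)-w(V(O)\cap\operatorname{int}\Pi)-c(Q_O\cap\Pi)-w(\operatorname{bd}\Pi).$$
Every vertex of $A$ is interior to some piece or lies on the boundary of some piece. Summing over the pieces and applying Lemma 11 twice gives the claim. ∎

### 4.2 The moves are thin

Call a vertex *active* if it is incident to a face in $\Pi$. A face of $B$ is *near* if its closure contains an active vertex, and *far* otherwise. We use the same words for the ties and for the faces of $H_\Pi$ that lie in such a face. A far face of $B$ is also a face of $H_\Pi$, and its label is $0$.

Form the tie graph of $H_\Pi$, using in the far faces the same jumps as for $B$. Let $M$ be obtained from it by deleting all far ties that are not in $\mathcal T$. The nodes of $M$ correspond to the tiles of $Y_\Pi$.

For a near face $\psi$ of $B$, let $M_\psi$ be the subgraph formed by the ties in $\psi$. This subgraph is connected. Indeed, the ties in one face of $H_\Pi$ connect all items incident to that face, and the faces inside $\psi$ are connected through shared edges. Every near tie of $\mathcal T$ can thus be replaced by a path in some $M_\psi$, so $M$ is connected.

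**Lemma 13.** *$M$ has a spanning tree in which every fundamental cut has at most $2\Delta+7$ edges.*

*Proof.* We may assume that $M$ is not a tree. Fix $f_0\in\Pi$. Passing from $H$ to its subgraph $H_\Pi$ does not increase distances in the incidence graph, where a deleted vertex is mapped to the face containing it. So in the incidence graph of $H_\Pi$, all active vertices are within distance $\Delta+1$ of $f_0$.

Every near face of $H_\Pi$ is incident to an active vertex. Indeed, it is either an entire near face of $B$, or it is incident to an edge of $H_\Pi$ outside $B$, whose endpoints are active. So all near faces are within distance $\Delta+2$ of $f_0$.

The same bound holds in the dual of the tie graph of $H_\Pi$. It also holds in the dual of $M$, because deleting ties only merges faces. The far ties of $M$ form a forest, so every face of $M$ is incident to a near tie. Hence the dual of $M$ has a spanning tree of depth at most $\Delta+3$. The ties not in this dual tree form a spanning tree of $M$. Its fundamental cuts are the fundamental cycles of the dual tree, and these have length at most $2\Delta+7$. ∎

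Root this spanning tree. We split a subtree by removing the subtrees of the children of its root one at a time, and continue recursively. Since $M$ has maximum degree at most $8$, at most $q:=8(2\Delta+8)$ ties of $M$ leave any part that occurs. The next lemma therefore completes the proof of Theorem 9.

**Lemma 14.** *If at most $q$ ties of $M$ leave $Y'\subseteq Y_\Pi$, then $Y'$ satisfies the conditions of Definition 7 with $k=q^2(4\kappa+3)$.*

*Proof.* Inactive vertices are not bought. The defect entries of inactive vertices and of far ties involve only the label $0$. The far ties of $\mathcal T$ belong to $M$, so at most $q$ of them leave $Y'$.

To each remaining entry we assign a connected subgraph of $M$, called its *probe*:

- for an active vertex, the corner ties around it;
- for a near corner tie of $\mathcal T$, the path of corner ties of $H_\Pi$ into which its corner is subdivided;
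- for a jump of $\mathcal T$ in a near face $\psi$, the graph $M_\psi$.

A probe contains all tiles that contribute to its entry. Each tie of $M$ lies in at most $4\kappa+2$ probes. So all but at most $q(4\kappa+2)$ probes lie entirely inside or entirely outside $Y'$. For such a probe, the entry of the defect of $Y'$ is zero, the vertex is not a portal, and the tie does not leave $Y'$. This proves conditions 1 and 2, and shows that at most $q(4\kappa+2)$ entries are nonzero.

Finally, consider a nonzero entry. A pair of sides contributes to it only if the pair has a nonzero label and exactly one of its two tiles is in $Y'$. The common face of the pair then belongs to $\Pi$ and contains a tie that leaves $Y'$. There are at most $q$ such faces. So each entry is a sum of at most $q$ labels, which proves condition 3. ∎

## 5 Finding optimal thin moves

We prove Lemma 8 in two steps. We first show that every move describes a solution, even if its tiles do not come from a drawing of regions. We then search for a cheap move.

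### 5.1 From moves to solutions

**Lemma 15.** *A move $Y$ of finite cost can be converted in polynomial time into a clean solution of cost at most $\operatorname{cost}(Y)$.*

*Proof.* The vertex entries of the defect vanish, so $x_Y$ is a circulation in characteristic two. Since $K$ is plane, there is a function $\pi$ on its faces such that $x_Y(e)$ is the sum of $\pi$ on the two sides of $e$.

For each side of a token, consider the sum of its label and the value of $\pi$ there. This sum is the same for both sides of an edge of $B$, because that edge has exactly one tile. It is also the same at both ends of a tie of $\mathcal T$, because the entry of that tie vanishes. As $\mathcal T$ is connected, the sum is constant. After adding a constant to $\pi$, we may assume that $\pi$ agrees with all labels of tokens.

Let $X$ be the set of bought or kept vertices, and let $Q$ be the set of given-up points. Then $\infty\notin Q$, and $\pi$ is constant on each face of $K[X]$. Suppose that two points of $T^+\setminus Q$ lie in the same face of $K[X]$. They have the same label, which must be $0$, so neither is in $Q_A$. Hence a curve joining them within that face crosses an edge $e$ of $A$, and $\pi=0$ on both sides of $e$.

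If an endpoint $v$ of $e$ is not bought, then $\pi$ is constant around $v$, so $s_v$ has label $0$ and $v$ is kept. Thus $e$ belongs to $K[X]$, a contradiction. So $(K[X],Q)$ is a solution, and deleting components makes it clean. ∎

### 5.2 The dynamic program

A *state* is a tuple $(j,S,P,D)$, where

- $j\le|E(K)|+|T^+|$ is a positive integer;
- $S$ is a set of tokens left by at most $k$ ties of $\mathcal T$;
- $P$ is a set of at most $k$ vertices;
- $D$ is a defect matrix with at most $k$ ones.

The set $S$ is determined, up to complementation, by the ties leaving it. So there are $(|E(K)|+|T|)^{O(k)}$ states. A draft *fits* a state if it has $j$ tiles, token set $S$, and defect $D$, and buys every vertex of $P$.

We store at most one fitting draft for each state, in order of increasing $j$. For $j=1$, we store a cheapest fitting tile. For $j>1$, we consider all unions of two stored drafts with disjoint token sets, and store a cheapest one that fits.

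*Proof of Lemma 8.* Let $Y$ be a $k$-thin move. Each part $Y'$ in its recursive splitting defines a state, with $P$ being the set of portals of $Y'$. We show by induction that the draft stored for this state costs at most $\operatorname{cost}(Y')$. This is clear for single tiles.

Let $Y'$ be split into $Y_1$ and $Y_2$, with portal sets $P_1$ and $P_2$. Then $P\subseteq P_1\cup P_2$, and the vertices bought by both $Y_1$ and $Y_2$ are exactly those of $P_1\cap P_2$. Hence
$$\operatorname{cost}(Y')=\operatorname{cost}(Y_1)+\operatorname{cost}(Y_2)-w(P_1\cap P_2).$$
The union of the drafts stored for $Y_1$ and $Y_2$ fits the state of $Y'$. Both of them buy $P_1\cap P_2$, so by induction their union costs at most the right-hand side.

Consequently, the cheapest stored move costs at most $\operatorname{cost}(Y)$, and we apply Lemma 15 to it. If no move of finite cost is stored, we return the current solution. ∎

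## 6 Constructing skeletons

We now prove Theorem 5. We first arrange that no cheap subgraph encloses a large penalty. We then choose a cell around each terminal, so large that a cheap solution can pass entirely outside it for only few terminals. Finally, we connect the boundaries of these cells into clusters and combine nested clusters into skeletons.

### 6.1 Tame instances

An instance is *tame* if

- **(T1)** $w(H)\ge\varepsilon\,c(\operatorname{enc}(H))$ for every subgraph $H$, and
- **(T2)** the union of the boundaries of the faces containing terminals has weight at most $2c(T)$.

**Lemma 16.** *A standard instance $I$ can be split in polynomial time into tame instances whose terminal sets partition $T$ and whose optima sum to at most $\operatorname{opt}(I)+2\varepsilon c(T)$. Their solutions can be combined into a solution of $I$ at an additional cost of at most $\varepsilon c(T)$.*

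*Proof.* Call a set $U$ of bounded faces *filled* if the other faces are connected in the dual, and *cheap* if $w(\partial U)<\varepsilon c(U)$. To *fill* a set, add all faces that it cuts off from the unbounded face in the dual. Filling preserves cheapness. As long as $T\ne\emptyset$, the set of all bounded faces is cheap and filled.

We can find an inclusion-wise minimal cheap filled set $U$ as follows. A filled proper subset of a filled set $U$ misses some face $\varphi\in U$ that shares an edge with a face outside $U$. For each such $\varphi$, a minimum cut computation finds a cheap subset of $U\setminus\{\varphi\}$ if there is one. Filling this subset does not leave $U\setminus\{\varphi\}$.

Let $K_U$ consist of the edges incident to a face in $U$. Its bounded faces are exactly those in $U$. It is connected, since otherwise the faces of one of its components would form a smaller cheap filled set. We create an instance on $K_U$ with the terminals in $U$, raising the weight of one vertex of $\partial U$ by $\varepsilon c(U)$.

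This instance satisfies (T2). For (T1), note that the faces enclosed by a subgraph $H$ of $K_U$ form a filled set $U'\subseteq U$ with $\partial U'\subseteq H$. If $U'\ne U$, then $U'$ is not cheap. If $U'=U$, then $H$ contains the raised vertex.

In the original instance, we remove the terminals in $U$ and set the weights on $\partial U$ to zero. This leaves a standard instance, on which we repeat.

Solutions of the two instances, together with $\partial U$, form a solution of the original instance. The additional cost is at most $w(\partial U)<\varepsilon c(U)$. Conversely, split the edges of an optimal solution into those in $K_U$ and the others, and add $\partial U$ to both parts. The two parts share only vertices of $\partial U$. So we obtain solutions of the two instances, and their total cost exceeds the optimum by at most $w(\partial U)+\varepsilon c(U)\le2\varepsilon c(U)$. Summing over all steps proves the lemma. ∎

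It therefore suffices to establish the conclusion of Theorem 5 for a tame instance, which we now fix. Let $\Lambda=4\varepsilon^{-5}$. For clustering we will use the following result.

**Theorem 17** ([BLM16, Theorem 1]). *Given a planar graph with a root $r$ and nonnegative vertex weights $w$ and prizes $\mu$, one can find in polynomial time a connected vertex set $X\ni r$ such that $w(X)+3\mu(V\setminus X)\le3\bigl(w(X')+\mu(V\setminus X')\bigr)$ for every connected vertex set $X'\ni r$.*

### 6.2 A cell for each terminal

Let $X$ be a connected set of points in a bounded face of a subgraph $H$. By (P1) and (P3), the components of $H$ that enclose $X$ form a nonempty nested sequence. Let $\operatorname{cell}(H,X)$ be the face of the innermost one that contains $X$. By (P1), a point of this cell lies in the same face of $H$ as $X$ unless it is enclosed by a component of $H$ inside the cell.

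Suppose that $H$ isolates $T'$. For $t\in T'$, let $J_t$ be the innermost component of $H$ enclosing $t$, and let $f_t=\operatorname{cell}(H,t)$. Distinct terminals with the same $J_t$ have distinct cells $f_t$, since they lie in different faces of $H$.

Given cells $z_t\ni t$, we call $t\in T'$ *exceptional* for $H$ if $c(f_t)>\varepsilon^{-2}c_t$ or if the closure $\bar z_t$ is contained in $f_t$. Note that
$$\text{if $t$ is not exceptional, then $J_t$ meets $\partial z_t$ or $J_t\subset z_t$.}\tag{1}$$
Indeed, otherwise $J_t$ avoids the connected set $\bar z_t$, which then lies in $f_t$.

**Lemma 18.** *One can compute in polynomial time cells $z_t\ni t$ and a vertex set $W$ with $w(W)\le2c(T)/\varepsilon$ such that:*

1. *$c(z_t)\le\Lambda c_t$ for all $t$, and $Z:=\bigcup_t\partial z_t$ has weight $O(\varepsilon^{-4})c(T)$;*
2. *if $H$ isolates $T'$, then the exceptional terminals in $T'$ have total penalty at most*
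$$6\varepsilon\,w(H)+\varepsilon^2\,w\Bigl(W\cap\bigcup_{t\in T'}\partial z_t\Bigr).$$

*Proof.* We construct the cells in two phases. In the first, each terminal pays for its own cell. In the second, terminals share the cost of heavy vertices.

*First phase.* Start with $z_t$ being the face of $K$ containing $t$. While there is a cell $f\supset\bar z_t$ with $w(\partial f)\le4\varepsilon^{-4}c_t$, replace $z_t$ by $f$. To find such a cell, say that a set $U$ of bounded faces *surrounds* $z_t$ if it contains every face whose closure meets $\bar z_t$. Minimize $w(\partial U)$ over these sets and take $\operatorname{cell}(\partial U,\bar z_t)$. Each step adds a face of $K$, so the phase ends. By (T1), $c(z_t)\le\Lambda c_t$.

*Second phase.* A pair $F$ of distinct vertices *serves* $t$ if both of the following exist:

- a set $U$ surrounding $z_t$ with $w(V(\partial U)\setminus F)+c(U)\le2\varepsilon^{-2}c_t$;
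- a path $P$ joining the two vertices of $F$ and avoiding $\bar z_t$, with $w(V(P)\setminus F)\le\varepsilon^{-2}c_t$.

This can be tested by one minimum cut and one shortest path computation. If $F$ serves $t$, let $g=\operatorname{cell}(\partial U\cup P,\bar z_t)$. Then $w(V(\partial g)\setminus F)\le3\varepsilon^{-2}c_t$.

We claim that $c(g)\le\Lambda c_t$. Only one component of $\partial U\cup P$ meets $F$. By (T1), the other components together enclose a penalty of at most $3\varepsilon^{-3}c_t$. If $g$ is a face of one of those, we are done. Otherwise, every terminal in $g$ lies in $U$ or is enclosed by one of them. Hence $c(g)\le(2\varepsilon^{-2}+3\varepsilon^{-3})c_t\le\Lambda c_t$.

Since the first phase has ended, $w(\partial g)>4\varepsilon^{-4}c_t$. So some vertex of $F$ on $\partial g$ has weight at least $\varepsilon^{-4}c_t$. To *anchor* $t$ using $F$ means to replace $z_t$ by $g$ and to declare this vertex the *anchor* of $t$. Each terminal is anchored at most once.

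The *star* at a vertex $h$ is computed greedily, starting from $L=C=\emptyset$. While there is a vertex $h'$ such that the unanchored terminals outside $C$ served by $\{h,h'\}$ have total penalty greater than $\varepsilon w(h')$, we add $h'$ to $L$ and these terminals to $C$. If at the end $c(C)>\varepsilon w(h)$, we *accept* the star. This means that we add $L\cup\{h\}$ to $W$ and anchor each terminal in $C$ using its pair. We repeat until no star is accepted.

An accepted star adds weight at most $2c(C)/\varepsilon$ to $W$, so $w(W)\le2c(T)/\varepsilon$. Property 1 follows from (T2) and the bounds above.

*Proof of property 2.* Fix a component $J$ of $H$ and consider the terminals $t\in T'$ with $J_t=J$. Their cells $f_t$ are distinct faces of $J$, so (T1) gives
$$\sum_tc(f_t)\le w(J)/\varepsilon.\tag{2}$$

Order the vertices of $J$ by nonincreasing weight, and let $V_j$ consist of the first $j$ of them. Let $F_t$ consist of the first two vertices of $\partial f_t$ in this order. If $m$ of the cells have at least three vertices in $V_j$, then their incidence graph with $V_j$ is simple, bipartite, and planar, so it has at most $2(j+m)$ edges. Hence $\sum_t|V_j\cap V(\partial f_t)\setminus F_t|\le2j$. Also, the distinct pairs $F_t\subseteq V_j$ form a simple planar graph, so there are at most $3j$ of them. Summation by parts gives
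$$\sum_tw(V(\partial f_t)\setminus F_t)\le2w(J),\qquad\sum_{\text{distinct pairs }F_t}\ \min_{v\in F_t}w(v)\le3w(J).\tag{3}$$

Sum these bounds over all components. By (2), the terminals with $c(f_t)>\varepsilon^{-2}c_t$ have total penalty at most $\varepsilon w(H)$. By (3), those with $w(V(\partial f_t)\setminus F_t)>\varepsilon^{-2}c_t$ have total penalty at most $2\varepsilon^2w(H)\le\varepsilon w(H)$. Every remaining exceptional terminal satisfies $\bar z_t\subset f_t$.

If such a terminal $t$ is unanchored, then $F_t$ serves it, as witnessed by the faces in $f_t$ and a path in $\partial f_t$. Write $F_t=\{h,h'\}$ with $h$ first in the order. The last star computed at $h$ was not accepted, so its set $C$ has penalty at most $\varepsilon w(h)$. The unanchored terminals outside $C$ that are served by $\{h,h'\}$ have penalty at most $\varepsilon w(h')$. By (3), the remaining unanchored terminals thus have total penalty at most $\varepsilon w(H)+3\varepsilon w(H)$.

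Finally, consider the remaining terminals with a given anchor $h$. Their cells $f_t$ all contain $h$, so they are faces of different components and are nested by (P3). The largest cell, say $f_{t^*}$, contains all these terminals. Their total penalty is therefore at most $\varepsilon^{-2}c_{t^*}\le\varepsilon^2w(h)$. Summing over the anchors completes the proof. ∎

### 6.3 Clusters and groups

**Lemma 19.** *One can compute in polynomial time vertex-disjoint connected subgraphs $C_1,C_2,\dots$, called clusters, with the following properties. Each cluster contains some $\partial z_t$, their union contains $Z$, and their total weight is at most $w(Z)+3c(T)/\varepsilon$. Moreover, let $H$ be any subgraph, and call $t$ late for $H$ if some component of $H$ meets both $\partial z_t$ and a cluster preceding the one that contains $\partial z_t$. Then the late terminals have total penalty at most $\varepsilon w(H)$.*

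*Proof.* To construct $C_i$, delete the earlier clusters and start from any remaining component of $Z$. Contract the current $C_i$ to a root of weight $0$. Contract every other remaining component of $Z$ to a vertex of weight $0$, with prize $\sum c_t/\varepsilon$ taken over the terminals whose $\partial z_t$ it contains. All other prizes are $0$.

Apply Theorem 17. Comparing its output $X$ with the root alone shows that $w(X)\le3\mu(X)$. If $\mu(X)>0$, we add $X$ to $C_i$, including the contracted components in it, and repeat. This gives the weight bound.

If $\mu(X)=0$, we finish $C_i$. Theorem 17 then yields $\mu(X')\le w(X')$ for every connected set $X'$ containing the root. Apply this to a component $J$ of $H$ for which $C_i$ is the first cluster that it meets. It follows that the terminals made late by $J$ have total penalty at most $\varepsilon w(J)$. ∎

By (P3), the clusters form a forest in which the parent of a cluster is the innermost other cluster enclosing it. We *attach* $C_i$ to its parent if some terminal $t$ satisfies
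$$C_i\subset z_t\quad\text{and}\quad c_t\le\Lambda\,c(\operatorname{enc}(C_i)).$$
A *group* is a maximal set of clusters connected by attachments. For a group $j$, let $R_j$ be the union of its clusters and let $T_j=\{t:\partial z_t\subseteq R_j\}$. The instance $I_j$ is $(K,w,T_j,c)$. We continue to measure $c(\cdot)$ of a region with respect to all of $T$.

**Lemma 20.** *Each $R_j$ is a $\Lambda^2$-skeleton of $I_j$. Moreover, if a cluster $C_i$ lies in $z_t$ and does not belong to the group of $t$, then $c(\operatorname{enc}(C_i))<c_t/\Lambda$.*

*Proof.* Consider a face of $R_j$ containing terminals of $T_j$, and let $t$ be one with the smallest penalty. The face lies in $z_t$, and $c(z_t)\le\Lambda c_t$. So it contains at most $\Lambda$ terminals of $T_j$.

The unbounded face of $R_j$ has one hole. The holes of any other face correspond to the attached children in one bounded face $\varphi$ of some cluster. Among the terminals witnessing these attachments, let $t$ have the smallest penalty. The boundary $\partial z_t$ belongs to that cluster or to one of its ancestors. It therefore avoids $\varphi$, and so $\varphi\subseteq z_t$. The children enclose disjoint subsets of $z_t$, each of penalty at least $c_t/\Lambda$. Hence there are at most $\Lambda^2$ of them.

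For the second statement, note that the cluster of $t$ is a proper ancestor of $C_i$. The cluster $C_i$ and all clusters between the two lie in one face of the cluster of $t$, and hence in $z_t$. One of them is not attached to its parent. It encloses $C_i$, and by the attachment rule it encloses a penalty less than $c_t/\Lambda$. ∎

We record a consequence. Let $t$ and $t'$ belong to different groups, so that $\partial z_t$ and $\partial z_{t'}$ are disjoint. If $\bar z_{t'}\subset z_t$, then the cluster of $t'$ lies in $z_t$. Thus
$$\bar z_{t'}\subset z_t\quad\Longrightarrow\quad c_{t'}<c_t/\Lambda.\tag{4}$$

### 6.4 Proof of the skeleton theorem

Property 1 of Theorem 5 and the bound on $\kappa$ follow from Lemmas 18–20.

*Property 2.* Let $(O,Q)$ be optimal, so that $w(O)\le c(T)$. In addition to $Q$, give up all terminals that are exceptional or late for $O$. By Lemmas 18 and 19, this costs at most $9\varepsilon c(T)$.

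Fix a component $J$ of $O$ and consider the remaining terminals with $J_t=J$. By (1), each of them is either *touching*, meaning that $J$ meets $\partial z_t$, or *outer*, meaning that $J\subset z_t$. Since none of them is late, all touching terminals belong to the same cluster $C_i$.

Any two outer terminals $t,t'$ belong to the same group. Otherwise their cells, which both contain $J$, are nested by (P3), say $\bar z_{t'}\subset z_t$. By (P2) we have $t\in\operatorname{enc}(J)\subset z_{t'}$. Hence $c_t\le\Lambda c_{t'}$, contradicting (4).

Suppose that there are both touching and outer terminals, and that $C_i$ is not in the group of an outer terminal $t$. Then $C_i$ meets $z_t$ and avoids $\partial z_t$, so it lies in $z_t$. By Lemma 20, the touching terminals have total penalty less than $c_t/\Lambda\le\varepsilon c_t$, and we give them up. Over all components, this costs at most $\varepsilon c(T)$.

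Now the remaining terminals with $J_t=J$ belong to a single group, and we assign $J$ to that group. The components assigned to group $j$ isolate the remaining terminals of $T_j$. Indeed, $J_t$ separates $t$ from $\infty$. If neither $J_t$ nor $J_{t'}$ separated $t$ from $t'$, then both would enclose both terminals. We would then have $J_t=J_{t'}$ and $f_t=f_{t'}$, which is impossible. Therefore $\sum_j\operatorname{opt}(I_j)\le\operatorname{opt}(I)+10\varepsilon c(T)$.

*Property 3.* Let $(S_j,Q_j)$ be the given solutions and let $S=\bigcup_jS_j$, so that $\sum_jw(S_j)\le c(T)$. For $t\in T_j\setminus Q_j$, define $J_t$ and $f_t$ with respect to $S_j$. In addition to the sets $Q_j$, give up the terminals of each $T_j$ that are exceptional for $S_j$, and all terminals that are late for $S$. The graphs $R_j$ are vertex-disjoint, so Lemmas 18 and 19 bound the added cost by $9\varepsilon c(T)$.

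We claim that $S$ isolates the remaining terminals. Otherwise two of them, $t$ and $t'$, lie in one face of $S$. They must belong to different groups, and $t'\in f_t$ and $t\in f_{t'}$. Neither is exceptional, so their penalties differ by a factor of at most $\varepsilon^{-2}\le\Lambda$. By (4) and (P3), the closures $\bar z_t$ and $\bar z_{t'}$ are disjoint.

The component $J_t$ encloses $t'\notin z_t$, so by (P2) it does not lie in $z_t$. By (1), it meets $\partial z_t$. Likewise, $J_{t'}$ meets $\partial z_{t'}$. Since neither terminal is late, no component of $S$ meets both $\partial z_t$ and $\partial z_{t'}$. Hence $J_t$ avoids both $\partial z_{t'}$ and $J_{t'}$.

As $J_t$ has a point outside $\bar z_{t'}$, it avoids all of $\bar z_{t'}$. So $\bar z_{t'}\cup J_{t'}$ is a connected set that avoids $J_t$ and contains $t'\in f_t$. It follows that $J_{t'}\subset f_t$. By symmetry, $J_t\subset f_{t'}$. But two connected subgraphs cannot each lie in a bounded face of the other. This contradiction proves the claim, and with it Theorem 5. ∎
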